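\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\Stab}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Low influences in Markov random fields:\\ noise stability and the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

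\begin{abstract}
We determine how noise stable a low-influence function of \emph{dependent} variables can be. The variables form a Markov random field on a graph of bounded degree, and the noise is Glauber dynamics run for time $t$. We assume bounded interactions and a log-Sobolev inequality under all boundary conditions. This covers, for example, the Ising model on any such graph throughout the tree uniqueness regime.

We prove that low-influence functions obey Borell's Gaussian inequality with correlation $e^{-\lambda t}$, where $\lambda$ is the exact spectral gap of the dynamics. For product measures this is the Majority Is Stablest theorem. The bound is asymptotically attained on every growing sequence of vertex-transitive systems, by thresholding an eigenfunction. For the Ising model, majority is stablest on the cycle at every positive temperature, but it is not stablest on tori of dimension two or more.
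\end{abstract}

\section{Introduction}

\subsection{Influences without independence}

A function $f:\{-1,1\}^n\to\{-1,1\}$ can be viewed as a rule for deciding an election. One would like the outcome to survive small changes in the ballots without giving much power to any one voter. For independent uniform ballots, the best possible was identified by Mossel, O'Donnell and Oleszkiewicz \cite{MOO}, confirming a conjecture from \cite{KKMO}.

\paragraph{Majority Is Stablest Theorem:} Fix $t>0$, and obtain $X_t$ from a uniform $X_0$ by resampling each bit at rate one for time $t$. If $\E f=0$ and the influences of $f$ tend uniformly to zero, then
\[
\Pr[f(X_0)\ne f(X_t)]\ \ge\ \tfrac1\pi\arccos(e^{-t})-o(1),
\]
and majority attains this bound.

\medskip
Voters, however, listen to their neighbors. The standard model for this is a Markov random field $\mu$, such as the Ising model. The corresponding noise is \emph{Glauber dynamics}, in which each voter occasionally redraws an opinion conditionally on those of the neighbors. Koehler, Lifshitz, Minzer and Mossel \cite{KLMM} began a theory of influences for such measures, proving the Kahn--Kalai--Linial and Talagrand inequalities on bounded-degree graphs with correlation decay. Those inequalities hold up to constant factors. The sharp extremal question is the following.

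\begin{problem}\label{prob}
For a rapidly mixing Markov random field, how stable under Glauber dynamics can a function with low influences be? Is majority optimal?
\end{problem}

The spectral gap $\lambda$ by itself shows that a balanced rule changes with probability at least $(1-e^{-\lambda t})/2$. We will see that the true lower bound is $\frac1\pi\arccos(e^{-\lambda t})$, which for small $t$ has order $\sqrt t$ instead of $t$. Several things stand in the way of the usual proofs. There is no product basis of eigenfunctions, and $\lambda$ is rarely explicit. Log-Sobolev and curvature estimates have their own constants, in general smaller than $\lambda$. On an expander one cannot even cut the system into nearly independent blocks.

Our approach is to linearize $f$ around a sample $X$. In the derivative of $f$ at each site, we freeze the distant spins at their values in $X$ and take the nearby spins from an independent sample. When the influences are low, the resulting vector field has the same local statistics as the gradient of $f$. We show that it is itself nearly the gradient of a function of the second sample. The spectral gap can then be applied separately for each $X$, and this takes the place of a curvature bound.

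\subsection{Outline of the paper}

Section~\ref{sec:results} states the results. Section~\ref{sec:lin} develops the linearization, and Section~\ref{sec:upper} deduces the Gaussian bounds. Section~\ref{sec:opt} constructs optimal rules and shows that majority need not be one. Two elementary estimates are proved in the appendix.

\subsection{Related work}

Majority Is Stablest rests on Borell's theorem \cite{Borell}. It has been extended to general correlated product spaces \cite{Mossel}, and invariance principles are known for the slice and multislice \cite{FKMW,BKLM}, which are exchangeable. Noise sensitivity bounds were recently transferred from the uniform measure to Ising models in \cite{CGMV}. Those are upper bounds on sensitivity for particular classes of functions, the opposite direction to ours. We know of no earlier sharp Gaussian bound for general low-influence functions of an interacting field.

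We borrow several techniques. The semigroup interpolation in Section~\ref{sec:upper} is that of Mossel and Neeman \cite{MN}, in the general form given by Ledoux \cite{Ledoux}; see \cite{DMN} for a discrete counterpart. Smoothing first, and then using low influences to discard higher Taylor terms, is as in \cite{MOO}. Letting the semigroup act on vector fields is in the spirit of Helffer and Sj\"ostrand \cite{HS}. The proof of Proposition~\ref{prop:closed} uses a Bochner-type identity as in \cite{BCDP} and the shattering of random subsets as in \cite{CLV}. The passage from a spectral gap to decay of correlations follows \cite{BKMP}, and Lemma~\ref{lem:sweep} is a ``sweeping out'' estimate of the kind used in \cite{SZ}.

\section{Our results}\label{sec:results}

\subsection{Influences and noise stability in spin systems}

Let $V$ be the vertex set of a finite graph and let $\Sigma$ be a finite set with $|\Sigma|\ge2$. Let $\mu$ be a fully supported probability measure on $\Omega=\Sigma^V$. For $\Lambda\subseteq V$, write $E_\Lambda$ for conditional expectation given the spins outside $\Lambda$. Put
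\[
E_i=E_{\{i\}},\qquad Q_i=I-E_i,\qquad H=\sum_iQ_i,\qquad P_t=e^{-tH}.
\]
Thus $P_t$ is the semigroup of Glauber dynamics with rate-one updates. We write $(X_t)$ for the stationary process and $\lambda$ for the least nonzero eigenvalue of $H$. Norms and inner products are those of $L^2(\mu)$. Influences and noise stability are defined by
\[
\Inf_i(f)=\|Q_if\|^2,\qquad \Stab_t(f)=\ip f{P_tf}=\E[f(X_0)f(X_t)].
\]

\begin{definition}
We call $\mu$ a \emph{$(\Delta,\alpha,\gamma)$-system} if the following hold.
\begin{enumerate}
\item The graph has maximum degree at most $\Delta$.
\item The conditional law of each spin, given all the others, depends only on its neighbors and gives every value probability at least $\alpha>0$.
\item For a constant $\gamma>0$, every $\Lambda\subseteq V$ and every $h$, we have pointwise
\begin{equation}\label{eq:lsi}
E_\Lambda\Big[h^2\log\frac{h^2}{E_\Lambda h^2}\Big]\le\frac2\gamma\sum_{i\in\Lambda}E_\Lambda(Q_ih)^2 .
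\end{equation}
\end{enumerate}
\end{definition}

Linearizing \eqref{eq:lsi} gives the Poincar\'e inequality
\begin{equation}\label{eq:poi}
E_\Lambda(h-E_\Lambda h)^2\le\frac1\gamma\sum_{i\in\Lambda}E_\Lambda(Q_ih)^2 .
\end{equation}
Hence $\lambda\ge\gamma$. Testing on a function of one spin gives $\lambda\le1$.

Condition 3 is a standard form of ``high temperature''. On $\mathbb Z^d$ it corresponds to Dobrushin--Shlosman mixing \cite{SZ}. For pairwise interactions satisfying conditions 1 and 2, it follows from spectral independence under all pinnings \cite{CLV}. In particular it holds under Dobrushin's condition \cite{BCCPSV}, and for the Ising model with bounded field whenever $(\Delta-1)\tanh|\beta|<1$ \cite{CLV}.

\subsection{The Gaussian bound}

Let $N,N'$ be standard normal variables with correlation $\rho$ and distribution function $\Phi$. Set
\[
\Gamma_\rho(p,q)=\Pr[N\le\Phi^{-1}(p),\ N'\le\Phi^{-1}(q)].
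\]

\begin{theorem}\label{thm:main}
For all $\Delta,\alpha,\gamma$ and all $t,\eps>0$ there is $\tau>0$ with the following property. In any $(\Delta,\alpha,\gamma)$-system, if $f,g:\Omega\to[0,1]$ have all influences at most $\tau$, then
\[
\Gamma_{-\rho}(\E f,\E g)-\eps\ \le\ \E[f(X_0)g(X_t)]\ \le\ \Gamma_\rho(\E f,\E g)+\eps,\qquad\text{where }\rho=e^{-\lambda t}.
\]
\end{theorem}

The parameters $\Delta,\alpha,\gamma$ affect only how small the influences must be. The bound itself involves the true gap $\lambda$.

We obtain Theorem~\ref{thm:main} from a more general statement. Following \cite{Ledoux}, call a function $J$ of two variables \emph{$\rho$-concave} if
\[
\begin{pmatrix}J_{11}&\rho J_{12}\\ \rho J_{12}&J_{22}\end{pmatrix}
\]
is everywhere negative semidefinite, where subscripts denote partial derivatives.

\begin{theorem}\label{thm:J}
For all $\Delta,\alpha,\gamma,M$ and all $t,\eps>0$ there is $\tau>0$ such that the following holds in any $(\Delta,\alpha,\gamma)$-system. Let $J\in C^3([0,1]^2)$ be $e^{-\lambda t}$-concave, with its derivatives of order at most $3$ bounded by $M$. If $f,g:\Omega\to[0,1]$ have all influences at most $\tau$, then
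\[
\E J(f(X_0),g(X_t))\le J(\E f,\E g)+\eps .
\]
\end{theorem}

Our $\tau$ comes from an iterated pigeonhole argument and is extremely small. We do not obtain a useful rate, and we do not treat hard constraints or unbounded degrees.

\subsection{Optimality and consequences}

Call a system \emph{transitive} if some vertex-transitive group of graph automorphisms preserves $\mu$.

\begin{theorem}\label{thm:sharp}
Let $\mu_n$ be $(\Delta,\alpha,\gamma)$-systems with gaps $\lambda_n$. Fix $t>0$ and $p\in(0,1)$, and put $\rho_n=e^{-\lambda_nt}$.
\begin{enumerate}
\item[(a)] Suppose $H\phi_n=\lambda_n\phi_n$, $\|\phi_n\|=1$ and $\max_i\Inf_i(\phi_n)\to0$. Then the pair $(\phi_n(X_0),\phi_n(X_t))$ is asymptotically standard bivariate normal with correlation $\rho_n$. The functions $f_n=\mathbf 1\{\phi_n\le\Phi^{-1}(p)\}$ satisfy
\[
\max_i\Inf_i(f_n)\to0,\qquad \E f_n\to p,\qquad \Stab_t(f_n)-\Gamma_{\rho_n}(p,p)\to0 .
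\]
\item[(b)] Such $\phi_n$ exist whenever the systems are transitive and $|V_n|\to\infty$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:sharp} answer the first question in Problem~\ref{prob}. Since $\Gamma_\rho(\frac12,\frac12)=\frac14+\frac1{2\pi}\arcsin\rho$, the balanced case reads as follows.

\begin{corollary}
In a $(\Delta,\alpha,\gamma)$-system, every $f:\Omega\to\{-1,1\}$ with $\E f=0$ and sufficiently small influences satisfies
\[
\Pr[f(X_0)\neq f(X_t)]\ge\tfrac1\pi\arccos(e^{-\lambda t})-\eps .
\]
\end{corollary}

For the second question, consider the zero-field Ising model $\mu(x)\propto\exp(\beta\sum_{\{i,j\}\text{ edge}}x_ix_j)$ on $\{-1,1\}^V$. Let $\Maj=\mathbf 1\{\sum_ix_i>0\}$.

\begin{theorem}\label{thm:ising}
Fix $\beta>0$ and $t>0$.
\begin{enumerate}
\item[(a)] On the cycle of length $\ell\to\infty$, majority asymptotically attains the bound of Theorem~\ref{thm:main}, with $\lambda=1-\tanh2\beta$.
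\item[(b)] Let $d\ge2$. Suppose the models on $(\mathbb Z/\ell\mathbb Z)^d$ are $(2d,\alpha,\gamma)$-systems for all $\ell$, as holds when $(2d-1)\tanh\beta<1$. Then there is $c>0$ such that $\Stab_t(\Maj)\le\Gamma_{e^{-\lambda t}}(\frac12,\frac12)-c$ for all large $\ell$.
\end{enumerate}
\end{theorem}

In case (b), the rules of Theorem~\ref{thm:sharp} therefore beat majority, however weak the interaction.

\section{Linearization}\label{sec:lin}

\subsection{Setup and notation}

Fix a $(\Delta,\alpha,\gamma)$-system and $t>0$. Write $\rho=e^{-\lambda t}$ and $(X,Y)=(X_0,X_t)$. Constants $C$ depend only on $\Delta,\alpha,\gamma$, and on $t,L,M$ where these appear. The ball of radius $r$ about $i$ is $B_i(r)$. It has at most $b(r)=(\Delta+1)^r$ sites.

The $Q_i$ are orthogonal projections, and $Q_ih=0$ if $h$ does not depend on $x_i$. If $\Lambda$ and $\Lambda'$ are disjoint and no edge joins them, then $E_\Lambda$ and $E_{\Lambda'}$ commute. If $x'$ is obtained from $x\sim\mu$ by an update at $i$, then
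\begin{equation}\label{eq:sym}
\|Q_ih\|^2=\tfrac12\E(h(x)-h(x'))^2 .
\end{equation}

A \emph{field} is a family $v=(v_i)_{i\in V}$ of functions on $\Omega$, normed by $\|v\|^2=\sum_i\|v_i\|^2$. It is a \emph{form} if $Q_iv_i=v_i$ for all $i$. The gradient $\nabla h=(Q_ih)_i$ is a form, and $\|\nabla h\|^2=\ip h{Hh}$. We also write
\[
|\nabla h|^2=\sum_i(Q_ih)^2,\qquad \omega(h)^2=\sum_i\E(Q_ih)^4 .
\]

\subsection{Transport of gradients}

Since $Q_i$ and $Q_j$ commute unless $i\sim j$, we have
\begin{equation}\label{eq:comm}
\nabla H=(H+A)\nabla,\qquad\text{where }(Av)_i=\sum_{j\sim i}(Q_iv_j-Q_jv_i)
\end{equation}
and $H$ acts on fields componentwise. Each row and each column of $A$ consists of at most $4\Delta$ terms $\pm I$ or $\pm E_l$, so $\|A\|\le4\Delta$. Now expand
\[
\nabla P_t=e^{-t(H+A)}\nabla=\sum_{k\ge0}(-1)^k\int_{t_0+\dots+t_k=t}P_{t_0}AP_{t_1}\cdots AP_{t_k}\nabla .
\]
This gives signed measures $\kappa_{ij}$ such that, for every $h$,
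\begin{equation}\label{eq:dyson}
Q_iP_th=\sum_j\int\Pi\,Q_jh\ d\kappa_{ij}(\Pi),\qquad \Pi=P_{t_0}U_1P_{t_1}\cdots U_kP_{t_k},
\end{equation}
where each $U_m$ is $I$ or some $E_l$. The terms of order $k$ involve only $j,l\in B_i(k)$. Their total variations form a matrix with row and column sums at most $(4\Delta t)^k/k!$.

Each $\Pi$ is a $\mu$-preserving Markov kernel: it is Glauber dynamics for time $t$ with at most $k$ extra updates inserted. In particular,
\begin{equation}\label{eq:infgrow}
\max_i\Inf_i(P_th)\le e^{8\Delta t}\max_i\Inf_i(h).
\end{equation}

Under $\E_\Pi$, let $Z\sim\mu$ and $Z'\sim\Pi(Z,\cdot)$. For a weight $W:\Omega^2\to\mathbb R$ and fields $v,v'$, define
\[
\T_W(v,v')=\sum_{i,j}\int\E_\Pi\big[W(Z,Z')\,v_i(Z)\,v'_j(Z')\big]\,d\kappa_{ij}(\Pi).
\]
By Cauchy--Schwarz and the Schur test,
\begin{equation}\label{eq:schur}
|\T_W(v,v')|\le e^{4\Delta t}\|W\|_\infty\|v\|\|v'\|.
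\end{equation}
The terms of order greater than $k$ obey the same bound with a constant that tends to $0$ as $k\to\infty$. For gradients and the weight $W=1$, the spectral gap gives much more:
\begin{equation}\label{eq:gap}
|\T_1(\nabla F,\nabla G)|=|\ip F{HP_tG}|\le\rho\,\|\nabla F\|\,\|\nabla G\|.
\end{equation}
The aim of this section is a weighted version of \eqref{eq:gap}.

Once functions $f,g$ are fixed, we identify a function $w$ of two real variables with the weight $w(f(\cdot),g(\cdot))$. Inside an expectation over $(X,Y)$, it is evaluated at $(f(X),g(Y))$.

\begin{lemma}\label{lem:chain}
Let $w$ be $C^2$ on a rectangle containing the range of $(f,g)$, with second derivatives bounded by $M$. For every form $v$,
\[
\sum_i\E[w\,v_i(X)]=\E\Big[\partial_1w\sum_iv_i(X)Q_if(X)\Big]+\T_{\partial_2w}(v,\nabla g)+\mathrm{Err},
\]
where $|\mathrm{Err}|\le C\|v\|(\omega(f)+\omega(g))$.
\end{lemma}

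\begin{proof}
Taylor's theorem gives $w(f,g)=w(E_if,g)+\partial_1w(f,g)Q_if+O((Q_if)^2)$. The second term gives the first expression on the right, and the third contributes $O(\|v\|\omega(f))$.

Put $h_p=w(p,g(\cdot))$. The first term contributes $\E[v_i\cdot P_th_p]$, evaluated at $p=E_if$. Since $E_if$ does not depend on $x_i$ and $E_iv_i=0$, we may replace $P_th_p$ by $Q_iP_th_p$. Applying \eqref{eq:dyson} for each value of $p$, we obtain
\[
\sum_j\int\E_\Pi\big[v_i(Z)\,(Q_jh_p)(Z')\big|_{p=E_if(Z)}\big]\,d\kappa_{ij}.
\]
Expanding about $E_jg$ shows that $Q_jh_p=\partial_2w(p,g)Q_jg+O\big((Q_jg)^2+E_j(Q_jg)^2\big)$. Replacing $p$ by $f(Z)$ adds a further error $O(|Q_if(Z)|\,|Q_jg(Z')|)$. Cauchy--Schwarz and the Schur test bound the total of these errors by $C\|v\|(\omega(f)+\omega(g))$.
\end{proof}

Call $u:\Omega\to[0,1]$ \emph{$L$-smooth} if $\|Hu\|\le L$. In that case $\|\nabla u\|^2\le L$.

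\begin{lemma}\label{lem:smooth}
If $u$ is $L$-smooth and $K\ge2$, then
\[
\sum_{i,j}\|Q_jQ_iu\|^2\le C,\qquad \sum_i\E\big[(Q_iu)^2\,\mathbf 1\{|Q_iu|>K\|Q_iu\|\}\big]\le\frac C{\log K}.
\]
Consequently $\omega(u)\to0$ as $\max_i\Inf_i(u)\to0$, uniformly over $L$-smooth $u$.
\end{lemma}

\begin{proof}
By \eqref{eq:comm}, the first sum equals $\|Hu\|^2-\ip{\nabla u}{A\nabla u}\le L^2+4\Delta L$. Next, \eqref{eq:lsi} and the inequality $y\log y\ge-1/e$ give
\[
\E[h^2\log_+(h^2/\|h\|^2)]\le\tfrac2\gamma\|\nabla h\|^2+\|h\|^2 .
\]
Apply this to $h=Q_iu$ and sum over $i$ to get the second bound. Finally, $|Q_iu|\le1$, so $\omega(u)^2\le K^2L\max_i\Inf_i(u)+C/\log K$ for every $K\ge2$.
\end{proof}

\subsection{Recognizing gradients from pairs of sites}

For a form $v$ and $\Lambda\subseteq V$, define
\[
\delta_\Lambda(v)=\min_F\sum_{i\in\Lambda}\|v_i-Q_iF\|^2,\qquad\delta_{ij}=\delta_{\{i,j\}}.
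\]
Then $\sqrt{\delta_\Lambda}$ is a seminorm that vanishes on gradients. The minimization can be carried out separately for each configuration outside $\Lambda$. For distinct nonadjacent $i,j$,
\begin{equation}\label{eq:curl}
\delta_{ij}(v)\le\|Q_jv_i-Q_iv_j\|^2\le2\delta_{ij}(v).
\end{equation}
For the first inequality, take $F=v_i+E_iv_j$. For the second, note that the middle expression is unchanged when a gradient is subtracted from $v$.

\begin{proposition}\label{prop:closed}
Every form satisfies $\delta_V(v)\le C\sum_{\{i,j\}}\delta_{ij}(v)$, where the sum is over pairs of distinct sites.
\end{proposition}

The point is that $C$ does not depend on $|V|$. We start from the following crude version, proved in the appendix.

\begin{lemma}\label{lem:crude}
There is $a=a(\alpha)\ge1$ such that $\delta_\Lambda(v)\le a^{|\Lambda|}\sum_{\{i,j\}\subseteq\Lambda}\delta_{ij}(v)$ for all $\Lambda$.
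\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
Write $s_\Lambda=\sum_{i\in\Lambda}v_i$. Since $E_\Lambda s_\Lambda=0$, we have $\sum_{i\in\Lambda}\ip{v_i}{Q_iF}=\ip{s_\Lambda}{F-E_\Lambda F}$. By \eqref{eq:poi}, the projection of $(v_i)_{i\in\Lambda}$ onto gradients therefore has squared norm at most $\|s_\Lambda\|^2/\gamma$. That is,
\begin{equation}\label{eq:div}
\sum_{i\in\Lambda}\|v_i\|^2\le\delta_\Lambda(v)+\|s_\Lambda\|^2/\gamma .
\end{equation}

Fix $\Lambda$ with $|\Lambda|=k$. Subtracting the optimal gradient changes none of the $\delta$'s. So we may assume that $s_\Lambda=0$ and $\delta_\Lambda=\sum_{i\in\Lambda}\|v_i\|^2$. We draw two conclusions.

First, $s_{\Lambda\setminus i}=-v_i$. Thus \eqref{eq:div} gives $\delta_{\Lambda\setminus i}\ge\delta_\Lambda-c\|v_i\|^2$ with $c=1+1/\gamma$, and hence
\begin{equation}\label{eq:down}
\frac1k\sum_{i\in\Lambda}\delta_{\Lambda\setminus i}\ge\Big(1-\frac ck\Big)\delta_\Lambda .
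\end{equation}

Second, let $S$ range over the connected components of $\Lambda$. If $i$ and $j$ lie in different components, then
\[
\ip{v_i}{v_j}=\ip{Q_jv_i}{Q_iv_j}\ge-\tfrac14\|Q_jv_i-Q_iv_j\|^2\ge-\tfrac12\delta_{ij}.
\]
Expanding $\|\sum_Ss_S\|^2=0$ gives $\sum_S\|s_S\|^2\le D$, where $D=\sum_{\{i,j\}}\delta_{ij}$. Applying \eqref{eq:div} to each component, we find
\begin{equation}\label{eq:comp}
\delta_\Lambda\le\sum_S\delta_S+D/\gamma .
\end{equation}

Now let $n=|V|$ and $\theta=1/(4e\Delta a)$, where we may assume $\Delta\ge1$. If $\theta n<2c$, Lemma~\ref{lem:crude} suffices. Otherwise let $\Lambda$ be a uniformly random set of size $k_0=\lceil\theta n\rceil$. Iterating \eqref{eq:down} gives
\[
\delta_V\le\prod_{k=k_0+1}^n(1-c/k)^{-1}\,\E\delta_\Lambda\le\theta^{-2c}\,\E\delta_\Lambda .
\]
A given set of size $m$ lies in $\Lambda$ with probability at most $(2\theta)^m$. At most $(e\Delta)^m$ connected sets of size $m$ contain a given site. By Lemma~\ref{lem:crude},
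\[
\E\sum_S\delta_S\le D\sum_{m\ge1}(2e\Delta\theta a)^m=D .
\]
Together with \eqref{eq:comp}, this yields $\delta_V\le\theta^{-2c}(1+1/\gamma)D$.
\end{proof}

\subsection{Replacing a neighborhood by an independent copy}

\begin{lemma}\label{lem:replace}
For every $r$ and $\eta>0$ there is $r'>r$, depending only on $r,\eta,\Delta,\alpha,\gamma,t$, with the following property. Let $\Pi$ be a kernel as in \eqref{eq:dyson} whose extra updates lie in $B_i(r)$. Let $(Z,Z')$ be the corresponding pair, and let $(X,Y)$ be independent of it. Write
\[
\mathsf N=(Z,Z')|_{B_i(r)},\qquad\mathsf D=(Z,Z')|_{V\setminus B_i(r')},\qquad\mathsf D^*=(X,Y)|_{V\setminus B_i(r')}.
\]
Suppose $f,g$ have influences at most $\tau$, and $w$ is bounded by $M$ and $M$-Lipschitz. Then for every function $\Theta$,
\[
\big|\E[w(f(Z),g(Z'))\,\Theta(\mathsf N,\mathsf D)]-\E[w(f(X),g(Y))\,\Theta(\mathsf N,\mathsf D^*)]\big|\le C\|\Theta\|_\infty\big(\eta+\sqrt{b(r')\tau}\big).
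\]
\end{lemma}

\begin{proof}
By \eqref{eq:poi}, $\|f-E_{B_i(r')}f\|^2\le b(r')\tau/\gamma$, and likewise for $g$. Up to the stated error, the two weights can thus be replaced by one and the same function of $\mathsf D$ and of $\mathsf D^*$, respectively. It remains to choose $r'$ so that the laws of $(\mathsf N,\mathsf D)$ and $(\mathsf N,\mathsf D^*)$ are within $\eta$ in total variation.

Construct the dynamics from independent Poisson clocks with independent uniform marks. A disagreement between two processes that use the same marks can spread only along a path whose sites update in order. Consider paths of $m$ sites outside $B_i(s)$ with one end adjacent to $B_i(s)$. The probability that the clocks along some such path ring in order, in either direction, within time $T$ is at most
\begin{equation}\label{eq:speed}
2b(s+1)(\Delta T)^m/m!\,.
\end{equation}
This tends to zero as $m\to\infty$.

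We choose $r<r_1<r_2<r'$ in turn. If $r_1$ is large, then with high probability $\mathsf N$ is unchanged when all updates outside $B_i(r_1)$ are suppressed. It is then a function of $Z|_{B_i(r_1+1)}$ and the clocks and marks in $B_i(r_1)$.

Next, let $h$ be the indicator of a configuration on $B_i(r_1+1)$. Put $\Lambda=B_i(r_2)$, and let $P^\Lambda_T$ be the dynamics that updates only in $\Lambda$. Since $E_\Lambda h=E_\Lambda P^\Lambda_Th$,
\[
\|E_\Lambda h-\E h\|\le\|P^\Lambda_Th-P_Th\|_\infty+e^{-\gamma T}.
\]
By \eqref{eq:speed}, this is as small as we like if first $T$ and then $r_2$ is large. Sum over the at most $\alpha^{-b(r_1+1)}$ configurations. It follows that the joint law of $Z|_{B_i(r_1+1)}$ and $Z|_{V\setminus B_i(r_2)}$ is close to a product in total variation.

Finally, if $r'$ is large, then with high probability $\mathsf D$ is unchanged when all updates in $B_i(r_2+1)$ are suppressed, including the extra ones. It is then a function of $Z|_{V\setminus B_i(r_2)}$ and the clocks and marks outside $B_i(r_2+1)$. The same function describes $\mathsf D^*$ with high probability. The two families of clocks and marks are independent of each other and of $Z$, so the claim follows.
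\end{proof}

\subsection{Separating near from far}

We next show that, for suitable radii, the derivative at $i$ hardly depends on the spins at intermediate distance from $i$. The following estimate, proved in the appendix, keeps the constants independent of the size of a boundary.

\begin{lemma}\label{lem:sweep}
For disjoint sets $S,\Lambda\subseteq V$ and every $h$,
\[
\sum_{j\in S}\|Q_jE_\Lambda h\|^2\le C\Big(\sum_{j\in S}\|Q_jh\|^2+\|h-E_\Lambda h\|^2\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:sep}
Given $L$ and $\eps>0$, there is a function $K:\mathbb N\to[1,\infty)$ with the following property. For every function $\mathcal F:\mathbb N\to\mathbb N$ with $\mathcal F(r)>r$, there is a bound $R_*$ such that any $L$-smooth $f,g$ admit a radius $2\le R\le R_*$ as follows. With $R'=\mathcal F(R)$, for each $u\in\{f,g\}$ there is a form $\psi$ satisfying
\begin{enumerate}
\item[(i)] $\psi_i$ depends only on the spins in $B_i(R)$ and those outside $B_i(R')$;
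\item[(ii)] $|\psi_i|\le K(R)\|Q_iu\|$;
\item[(iii)] $\|\psi-\nabla u\|^2\le\eps$;
\item[(iv)] $\sum_{\{i,j\}:\,\mathrm{dist}(i,j)\le R}\delta_{ij}(\psi)\le\eps$.
\end{enumerate}
Both $K$ and $R_*$ are uniform over $(\Delta,\alpha,\gamma)$-systems.
\end{lemma}

\begin{proof}
It is enough to prove (iii) and (iv) with $C\eps$ in place of $\eps$. Let
\[
m(r,s)=\sum_{u\in\{f,g\}}\ \sum_{r<\mathrm{dist}(i,j)\le s}\|Q_jQ_iu\|^2 .
\]
By Lemma~\ref{lem:smooth}, the sum of $m$ over disjoint intervals is at most some constant $C_0$.

Given $R_0\ge1$, consider $\lceil C_0b(R_0)/\eps\rceil$ consecutive intervals $(r,\mathcal F(r)]$, starting from $r=R_0+1$. They lie in an interval $(R_0,\mathcal G(R_0)]$ that does not depend on $f,g$, and one of them has mass at most $\eps/b(R_0)$. Similarly, one of $\lceil C_0/\eps\rceil$ consecutive intervals $(r,\mathcal G(r)]$, starting from $r=1$, has mass at most $\eps$. Take $R_0$ to be its left endpoint. We obtain bounded radii $1\le R_0<R$ with
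\[
m(R_0,R')\le\eps,\qquad m(R,R')\le\eps/b(R_0).
\]

Put $\Lambda_i=B_i(R')\setminus B_i(R)$ and $\psi^0_i=E_{\Lambda_i}Q_iu$. This is a form, because $Q_i$ commutes with $E_{\Lambda_i}$. By \eqref{eq:poi}, the error $e=\psi^0-\nabla u$ satisfies $\|e\|^2\le\eps/(\gamma b(R_0))$.

For pairs at distance at most $R_0$, use $\delta_{ij}(\psi^0)\le\|e_i\|^2+\|e_j\|^2$. These pairs contribute at most $\eps/\gamma$ to (iv). For pairs at distance in $(R_0,R]$, \eqref{eq:curl} gives
\[
\delta_{ij}(\psi^0)\le2\|Q_j\psi^0_i\|^2+2\|Q_i\psi^0_j\|^2 .
\]
Apply Lemma~\ref{lem:sweep} with $h=Q_iu$, $\Lambda=\Lambda_i$ and $S=B_i(R)\setminus B_i(R_0)$, and sum over $i$. These pairs contribute at most $C(m(R_0,R)+\|e\|^2)\le C\eps$.

It remains to truncate. Set
\[
\psi_i=Q_iE_{\Lambda_i}\big[Q_iu\cdot\mathbf 1\{|Q_iu|\le\tfrac12K(R)\|Q_iu\|\}\big].
\]
This is a form satisfying (i) and (ii). By Lemma~\ref{lem:smooth} we can choose $K(R)$, independently of $\mathcal F$, so that $\|\psi-\psi^0\|^2\le\eps/b(R)$. Then (iii) and (iv) pass from $\psi^0$ to $\psi$.
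\end{proof}

\subsection{The weighted contraction estimate}

\begin{proposition}\label{prop:key}
Given $L,M$ and $\eps'>0$, there is $\tau>0$, uniform over $(\Delta,\alpha,\gamma)$-systems, such that the following holds. Let $f,g$ be $L$-smooth with influences at most $\tau$. Let $w,w_1,w_2$ be $M$-Lipschitz functions on $[0,1]^2$, bounded by $M$, with $w_1,w_2\ge0$ and $\rho^2w^2\le w_1w_2$. Then
\[
2\,|\T_w(\nabla f,\nabla g)|\le\E\big[w_1|\nabla f|^2(X)\big]+\E\big[w_2|\nabla g|^2(Y)\big]+\eps'.
\]
\end{proposition}

\begin{proof}
Let $\eps\in(0,1)$, and write $\approx$ for equality up to $C\sqrt\eps$. We choose parameters in the following order.
\begin{itemize}
\item Take $k$ so that the terms of order greater than $k$ obey \eqref{eq:schur} with constant $\eps$. Write $\T^{\le k}$ for the sum of the other terms.
\item Take $K$ from Lemma~\ref{lem:sep}. For each $R$, put $\eta=\eps/(b(R)K(R)^2)$ and $r=2R+k+1$. Let $r'$ be given by Lemma~\ref{lem:replace}, and set $\mathcal F(R)=r'+R+k$.
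\item Take $R_*$ from Lemma~\ref{lem:sep}. Choose $\tau$ so that $\sqrt{b(r')\tau}\le\eta$ for all $R\le R_*$.
\end{itemize}
Now let $R$ and the forms $\psi$ (for $f$) and $\chi$ (for $g$) be given by Lemma~\ref{lem:sep}, and write $K=K(R)$.

For $x\in\Omega$, define the \emph{linearization} $\psi^x$ by
\[
\psi^x_i(z)=\psi_i\big(z\text{ on }B_i(R),\ x\text{ outside }B_i(R')\big).
\]
For fixed $x$ this is a form in the variable $z$. Define $\chi^y$ in the same way. If $\mathrm{dist}(i,j)\le R+k$, then $\psi_j$ and $\chi_j$ depend only on spins in $B_i(r)$ or outside $B_i(r')$. So Lemma~\ref{lem:replace} applies to expressions built from them, with error $C\eta\|\Theta\|_\infty$.

\smallskip\noindent\emph{Step 1: the linearizations have the right statistics.}
Apply Lemma~\ref{lem:replace} to each term of $\T^{\le k}_w(\psi,\chi)$. By (ii), each error is at most $C\eta K^2\|Q_if\|\|Q_jg\|$. By the Schur test, the errors total at most $C\eps$. Together with (iii) and \eqref{eq:schur}, this gives
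\begin{equation}\label{eq:s1}
\T_w(\nabla f,\nabla g)\approx\T^{\le k}_w(\psi,\chi)\approx\E\big[w\,\T^{\le k}_1(\psi^X,\chi^Y)\big].
\end{equation}
Applying the lemma with $\Pi=P_t$ to $\psi_i^2$ and to $\chi_i^2$ gives
\begin{equation}\label{eq:s2}
\E\big[w_1|\nabla f|^2(X)\big]\approx\E\big[w_1\|\psi^X\|^2\big],\qquad \E\big[w_2|\nabla g|^2(Y)\big]\approx\E\big[w_2\|\chi^Y\|^2\big].
\end{equation}
The same argument with weight $1$ shows that $\E\|\psi^X\|^2$ and $\E\|\chi^Y\|^2$ are at most $C$. Hence $\T_1^{\le k}$ may be replaced by $\T_1$ in \eqref{eq:s1}.

\smallskip\noindent\emph{Step 2: the linearizations are nearly gradients.}
If $\mathrm{dist}(i,j)>R$, then $Q_j\psi^x_i=Q_i\psi^x_j=0$, so $\delta_{ij}(\psi^x)=0$ by \eqref{eq:curl}.

If $\mathrm{dist}(i,j)\le R$, write $\delta_{ij}(\psi)=\E\Theta$, where $\Theta$ is the minimum defining $\delta_{ij}$ computed conditionally on the spins off $\{i,j\}$. This function depends only on spins in $B_i(r)$ or outside $B_i(r')$. It is at most $K^2(\Inf_i(f)+\Inf_j(f))$. Evaluating it on the near spins of $z$ and the far spins of $x$ gives the corresponding conditional minimum for $\psi^x$. Lemma~\ref{lem:replace} and (iv) therefore give
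\[
\E\sum_{\{i,j\}}\delta_{ij}(\psi^X)\le\eps+C\eta\,b(R)K^2L\le C\eps .
\]
By Proposition~\ref{prop:closed}, $\E\,\delta_V(\psi^X)\le C\eps$. Likewise $\E\,\delta_V(\chi^Y)\le C\eps$.

\smallskip\noindent\emph{Step 3: apply the gap for each $(X,Y)$.}
Project $\psi^X$ and $\chi^Y$ orthogonally onto gradients. Using \eqref{eq:gap} for the projections and \eqref{eq:schur} for the remainders, we get
\[
|\T_1(\psi^X,\chi^Y)|\le\rho\|\psi^X\|\|\chi^Y\|+C\sqrt{\delta_V(\psi^X)}\,\|\chi^Y\|+C\|\psi^X\|\sqrt{\delta_V(\chi^Y)}.
\]
The last two terms have expectation at most $C\sqrt\eps$. For the first, the hypothesis on the weights gives
\[
2\rho|w|\,\|\psi^X\|\|\chi^Y\|\le w_1\|\psi^X\|^2+w_2\|\chi^Y\|^2 .
\]
Combining this with \eqref{eq:s1} and \eqref{eq:s2} proves the claim with error $C\sqrt\eps$. Now take $\eps$ small.
\end{proof}

\section{Proofs of the Gaussian bounds}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:J}]
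Write $f_s=P_sf$ and $g_s=P_sg$. Choose $0<\sigma\le t/4$ with $4\sigma M\le\eps/3$. Put $t'=t-2\sigma$ and $\rho'=e^{-\lambda t'}$.

Given $(X_\sigma,X_{t-\sigma})$, the variables $f(X_0)$ and $g(X_t)$ are independent, with means $f_\sigma(X_\sigma)$ and $g_\sigma(X_{t-\sigma})$. Since $J$ is concave in each argument separately,
\[
\E J(f(X_0),g(X_t))\le\E J(f_\sigma(X),g_\sigma(Y)),
\]
where now $(X,Y)=(X_0,X_{t'})$. We have $0\le\rho'-e^{-\lambda t}\le2\sigma$. Hence
\[
\tilde J(p,q)=J(p,q)-\sigma M(p^2+q^2)
\]
is $\rho'$-concave, and it differs from $J$ by at most $2\sigma M$. Define $\Psi(s)=\E\tilde J(f_s(X),g_s(Y))$. It suffices to show that $\Psi(\sigma)\le\tilde J(\E f,\E g)+2\eps/3$.

Since $\|f_T-\E f\|$ and $\|g_T-\E g\|$ are at most $e^{-\gamma T}$, we can fix $T>\sigma$ with $\Psi(T)\le\tilde J(\E f,\E g)+\eps/3$. For $s\in[\sigma,T]$, the functions $f_s$ and $g_s$ are $\sigma^{-1}$-smooth, because $ye^{-sy}\le1/s$ for $y\ge0$. By \eqref{eq:infgrow}, their influences are at most $e^{8\Delta T}\tau$. Below, $o(1)$ tends to zero with $\tau$, uniformly in $s\in[\sigma,T]$ and in the system.

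Differentiating,
\[
\Psi'(s)=-\E[\tilde J_1\,Hf_s(X)]-\E[\tilde J_2\,Hg_s(Y)].
\]
We apply Section~\ref{sec:lin} with time $t'$. Lemma~\ref{lem:chain} with $w=\tilde J_1$ and $v=\nabla f_s$, together with Lemma~\ref{lem:smooth}, gives
\[
\E[\tilde J_1\,Hf_s(X)]=\E\big[\tilde J_{11}|\nabla f_s|^2(X)\big]+\T_{\tilde J_{12}}(\nabla f_s,\nabla g_s)+o(1).
\]
Put $\mathcal A=\E[-\tilde J_{11}|\nabla f_s|^2(X)]$ and $\mathcal B=\E[-\tilde J_{22}|\nabla g_s|^2(Y)]$. By $\rho'$-concavity, Proposition~\ref{prop:key} applies with $(w,w_1,w_2)=(\tilde J_{12},-\tilde J_{11},-\tilde J_{22})$. It yields
\[
-\E[\tilde J_1\,Hf_s(X)]\ge\mathcal A-\tfrac12(\mathcal A+\mathcal B)-o(1).
\]
By reversibility we may exchange the roles of $(f,X)$ and $(g,Y)$, which gives
\[
-\E[\tilde J_2\,Hg_s(Y)]\ge\mathcal B-\tfrac12(\mathcal A+\mathcal B)-o(1).
\]
Adding the two, $\Psi'(s)\ge-o(1)$. Thus $\Psi(\sigma)\le\Psi(T)+\eps/3$ for small enough $\tau$.
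\end{proof}

\begin{remark}
The proof uses only that $P_\sigma f$ and $P_\sigma g$ have small influences, where $\sigma$ depends on $t,M,\eps$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $y=\Phi^{-1}(p)$ and $z=\Phi^{-1}(q)$. Let $\varphi$ be the standard normal density, and let $D$ be the density of $(N,N')$ at $(y,z)$. Direct differentiation, as in \cite{MN}, gives
\[
\partial_{pp}\Gamma_\rho=-\frac{\rho D}{\varphi(y)^2},\qquad\partial_{qq}\Gamma_\rho=-\frac{\rho D}{\varphi(z)^2},\qquad\partial_{pq}\Gamma_\rho=\frac D{\varphi(y)\varphi(z)}.
\]
So $\Gamma_\rho$ is $\rho$-concave. It is also $1$-Lipschitz in each argument, and $\Gamma_\rho(p,q)\ge pq$.

For small $\eta>0$, set
\[
J(p,q)=\Gamma_\rho\big(\eta+(1-2\eta)p,\ \eta+(1-2\eta)q\big).
\]
This function is $\rho$-concave and within $2\eta$ of $\Gamma_\rho$. Its derivatives of order at most $3$ are bounded uniformly for $\rho\in[e^{-t},e^{-\gamma t}]$. Theorem~\ref{thm:J}, applied with error $\eta$, gives
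\[
\E[f(X_0)g(X_t)]\le\E J(f(X_0),g(X_t))+2\eta\le\Gamma_\rho(\E f,\E g)+5\eta .
\]
For the lower bound, replace $g$ by $1-g$ and use $\Gamma_{-\rho}(p,q)=p-\Gamma_\rho(p,1-q)$.
\end{proof}

\section{Optimal rules, and the failure of majority}\label{sec:opt}

\subsection{Thresholds of eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(a) Pass to a subsequence along which $\rho_n\to\rho\in(0,1)$ and $(\phi_n(X_0),\phi_n(X_t))$ converges in law to some $(U,U')$. By \eqref{eq:lsi}, $\E[\phi_n^2\log\phi_n^2]\le2/\gamma$, so the $\phi_n^2$ are uniformly integrable. Hence $U$ and $U'$ have a common distribution function $F$, mean $0$, variance $1$ and covariance $\rho$.

By \eqref{eq:sym}, any fixed Lipschitz function of $\phi_n$ has influences tending to zero. Apply Theorem~\ref{thm:main} to such functions, and then let them decrease to indicators of half-lines. We obtain
\begin{equation}\label{eq:cdf}
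\Pr[U\le y,\ U'\le z]\le\Gamma_\rho(F(y),F(z))=\Pr[G(N)\le y,\ G(N')\le z],
\end{equation}
where $G=F^{-1}\circ\Phi$. Let $c_k$ be the coefficients of $G$ in the orthonormal Hermite basis, so that $\sum_{k\ge1}c_k^2=1$. Hoeffding's identity says that
\[
\Cov(U,U')=\iint\big(\Pr[U\le y,U'\le z]-F(y)F(z)\big)\,dy\,dz .
\]
Together with \eqref{eq:cdf}, it gives
\[
\rho=\Cov(U,U')\le\Cov(G(N),G(N'))=\sum_{k\ge1}\rho^kc_k^2\le\rho .
\]
Equality forces $c_k=0$ for $k\ge2$, so the nondecreasing function $G$ is the identity. It also forces equality in \eqref{eq:cdf} almost everywhere. Thus $(U,U')$ has the law of $(N,N')$.

The claims about $\E f_n$ and $\Stab_t(f_n)$ follow. For the influences, note that for any Lipschitz $h$,
\[
\|Q_if_n\|\le\|f_n-h(\phi_n)\|+\mathrm{Lip}(h)\,\|Q_i\phi_n\|.
\]
Since the limit law has no atoms, $h$ can be chosen to make the limit of the first term arbitrarily small.

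(b) Let the $\lambda$-eigenspace have dimension $m$. Each $\Inf_i$ is a nonnegative quadratic form on it, and these forms sum to $\lambda\|\cdot\|^2$. By transitivity, each has trace $\lambda m/|V|$. A standard Gaussian vector $\xi$ in the eigenspace therefore satisfies
\[
\E\sum_i\Inf_i(\xi)^2\le\frac{3\lambda^2m^2}{|V|}\le\frac3{|V|}\,\E\|\xi\|^4 .
\]
So some unit eigenfunction has all influences at most $\sqrt{3/|V|}$.
\end{proof}

\subsection{Majority in the Ising model}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Let $n=|V|$ and $u=n^{-1/2}\sum_ix_i$. Then
\[
Hu=n^{-1/2}\sum_i\Big(x_i-\tanh\Big(\beta\sum_{j\sim i}x_j\Big)\Big).
\]

(a) On the cycle, Dobrushin's condition reads $\tanh2\beta<1$, which always holds. The formula above becomes $Hu=(1-\tanh2\beta)u$, and this eigenvalue is the gap \cite[Chapter 15]{LP}. By symmetry, $u/\|u\|$ has all influences equal to $\lambda/n$. Apply Theorem~\ref{thm:sharp}(a) to $-u/\|u\|$. Ties have vanishing probability by the normal limit.

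(b) We first show that $u$ is not close to an eigenfunction. Each $H^ku$ has mean zero and is $n^{-1/2}$ times a sum of bounded local functions, one for each site. By \eqref{eq:poi}, $\|H^ku\|$ is bounded as $\ell\to\infty$. So the spectral measure $\nu$ of $u$ has bounded mass and bounded moments.

Choose a positive fraction of the sites, at mutual distance at least $10$. Condition on all spins except the neighbors of the chosen sites. Then $(H-\lambda)u$ is a constant plus a sum of independent terms, one for each chosen site $i$. Take the mixed third difference of this term in the spins at $i+e_1$, $i-e_1$ and $i+e_2$, with the other neighbors of $i$ summing to $1$. The only common neighbor of these three sites is $i$, so the difference has absolute value
\[
n^{-1/2}\,|\tanh4\beta-2\tanh2\beta|>0 .
\]
Each term thus has conditional variance at least $c/n$, and therefore $\int(y-\lambda)^2d\nu(y)\ge c'>0$. Since $\nu$ lives on $[\lambda,\infty)$ and has bounded mass and fourth moment, $\nu([\lambda+c'',\infty))\ge c''$ for some $c''>0$. Hence $\|u\|$ is bounded below, and
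\begin{equation}\label{eq:corr}
\rho_u:=\ip u{P_tu}/\|u\|^2\le e^{-\lambda t}-c_0
\end{equation}
for some $c_0>0$ independent of $\ell$.

It remains to show that $(u(X),u(Y))$ is asymptotically normal. Let $v=\int_0^\infty\nabla P_su\,ds=\nabla H^{-1}u$. Then $\sum_iv_i=u$ and $\|v\|$ is bounded. Let $w$ be bounded with bounded first and second derivatives. Since $\omega(u)=O(n^{-1/2})$, Lemma~\ref{lem:chain} with $f=g=u$ gives
\[
\E[w\,u(X)]=\E\Big[\partial_1w\sum_iv_i(X)Q_iu(X)\Big]+\T_{\partial_2w}(v,\nabla u)+o(1).
\]

For any $\eps>0$, the form $v$ is within $\eps$ of a field whose $i$th entry is $O_\eps(n^{-1/2})$ and depends only on spins within distance $O_\eps(1)$ of $i$. To see this, cut off the integral using $\|\nabla P_su\|\le e^{-\gamma s}\|\nabla u\|$, truncate \eqref{eq:dyson}, and apply \eqref{eq:speed}. Lemma~\ref{lem:replace}, with $\Theta$ depending only on $\mathsf N$, now factors the weights out of both terms, as in Step 1 of Proposition~\ref{prop:key}. Letting $\ell\to\infty$ and then $\eps\to0$, we get
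\[
\E[w\,u(X)]=\|u\|^2\,\E[\partial_1w]+\ip u{P_tu}\,\E[\partial_2w]+o(1).
\]
By reversibility, the symmetric identity holds for $u(Y)$. Take $w$ to be the real and imaginary parts of $e^{\mathrm i(\xi y+\zeta z)}$. The two identities show that every subsequential limit of $(u(X),u(Y))$ has a centered Gaussian characteristic function, with the limiting covariance.

Therefore $\Stab_t(\Maj)=\frac14+\frac1{2\pi}\arcsin\rho_u+o(1)$, and \eqref{eq:corr} completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:crude}}

Condition on the spins outside $\Lambda$, and compute all the $\delta$'s conditionally. Averaging at the end gives the lemma. Let $k=|\Lambda|$. Every configuration on $\Lambda$ has conditional probability at least $\alpha^k$.

To a move $x\to x'$ that changes only the spin at $i$, assign the increment $v_i(x')-v_i(x)$. These increments add along successive moves at the same site. If $v=\nabla F$, the increment equals $F(x')-F(x)$.

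Consider a square of four moves in the directions $i$ and $j$. The sum of its increments is unchanged when a gradient is subtracted from $v$. Subtracting the one that attains $\delta_{ij}$ shows that this sum is at most $8\alpha^{-k/2}\sqrt{\delta_{ij}}$ in absolute value.

Fix an order on $\Lambda$ and a base configuration. Define $F(x)$ to be the sum of the increments along the path that turns the base configuration into $x$, one site at a time in this order. For a move $x\to x'$ at $i$, the quantity
\[
F(x')-F(x)-(v_i(x')-v_i(x))
\]
is the total of the sums around at most $k$ squares, one for each site after $i$. Since $Q_iF-v_i$ has conditional mean zero in $x_i$, we conclude that
\[
|Q_iF-v_i|\le8k\,\alpha^{-k/2}\max_{j\ne i}\sqrt{\delta_{ij}}.
\]
Hence $\delta_\Lambda\le64k^3\alpha^{-k}\sum_{\{i,j\}\subseteq\Lambda}\delta_{ij}$, and we may take $a=512/\alpha$. \qed

\section{Proof of Lemma~\ref{lem:sweep}}

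For $s\in\Sigma$, let $x^{j\to s}$ be $x$ with its $j$th spin set to $s$. Put $D_{j,s}h(x)=h(x^{j\to s})-h(x)$. By \eqref{eq:sym},
\[
\frac\alpha2\sum_s\|D_{j,s}h\|^2\le\|Q_jh\|^2\le\frac12\sum_s\|D_{j,s}h\|^2 .
\]
Since $|\Sigma|\le1/\alpha$, it suffices to bound $\sum_{j\in S}\|D_{j,s}E_\Lambda h\|^2$ for a fixed $s$.

The ratio $w_j(x)=\mu(x^{j\to s})/\mu(x)$ lies in $[\alpha,1/\alpha]$ and depends only on the spins at $j$ and its neighbors. For $j\notin\Lambda$,
\[
D_{j,s}E_\Lambda h=\frac{E_\Lambda[w_jD_{j,s}h]+\Cov_\Lambda(w_j,h)}{E_\Lambda w_j},
\]
where $\Cov_\Lambda$ and $\Var_\Lambda$ are conditional on the spins outside $\Lambda$. The first term in the numerator contributes at most $C\sum_{j\in S}\|Q_jh\|^2$.

For the second, fix the spins outside $\Lambda$. For any real numbers $c_j$, \eqref{eq:poi} gives
\[
\Var_\Lambda\Big(\sum_{j\in S}c_jw_j\Big)\le\frac1\gamma\sum_{l\in\Lambda}\Big(\sum_{j\in S,\ j\sim l}\frac{|c_j|}\alpha\Big)^2\le\frac{\Delta^2}{\gamma\alpha^2}\sum_{j\in S}c_j^2 .
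\]
Taking $c_j=\Cov_\Lambda(w_j,h)$ and applying Cauchy--Schwarz yields
\[
\sum_{j\in S}\Cov_\Lambda(w_j,h)^2\le\frac{\Delta^2}{\gamma\alpha^2}\,\Var_\Lambda(h).
\]
Taking expectations completes the proof. \qed

\end{document}
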